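\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Quasilinear blowup]{Finite time blowup for quasilinear parabolic systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every space dimension $n \geq 1$ we construct a uniformly parabolic system of two equations, with smooth coefficients depending only on the solution, that has a bounded solution which becomes discontinuous in finite time. We also obtain unbounded solutions with every self-similar rate permitted by the energy inequality. For systems with more components we construct singular sets of dimension arbitrarily close to $n$, so the partial regularity theorem of Giaquinta and Struwe is sharp.
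\end{abstract}
\maketitle

\section{Introduction}
This paper concerns singularities of solutions $u : \R^n \times (t_0,t_1) \rightarrow \R^m$ to the linear system
\begin{equation}\label{Linear}
u_t = \dv(a(x,t)Du)
\end{equation}
and to the quasilinear system
\begin{equation}\label{Quasilinear}
u_t = \dv(a(u)Du).
\end{equation}
The coefficients are linear maps on the space $M^{m \times n}$ of matrices. They are measurable in (\ref{Linear}) and smooth in (\ref{Quasilinear}), and for some $\lambda,\,\Lambda > 0$ they satisfy
\begin{equation}\label{Ellipticity}
ap : p \geq \lambda|p|^2, \quad |ap| \leq \Lambda|p| \quad \text{for all } p \in M^{m \times n}.
\end{equation}
Weak solutions are distributional solutions with $u,\,Du \in L^2_{loc}$. A singular solution of (\ref{Quasilinear}) is in particular a singular solution of (\ref{Linear}), but it is harder to find, since the coefficients must agree at any two points where $u$ takes the same value.

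When $m = 1$, solutions are continuous by the theorem of Nash \cite{Na2}. When $n = m \geq 3$ there are the stationary singular solutions of De Giorgi \cite{DG} and Giusti--Miranda \cite{GM}, and the finite time singularities of Star\'a, John and Mal\'y \cite{SJM}, \cite{SJ}. The first planar examples are due to Mooney \cite{M1}, who treated (\ref{Linear}) with $n = m = 2$ and (\ref{Quasilinear}) with $n = 2,\, m = 4$.

Point singularities of the linear problem are by now well understood. Following an example of Frehse and Meinel \cite{FM} for $n \geq 3$, Mooney \cite{M2} constructed complex-valued solutions that blow up like $|x|^{-\mu}$, for all $n \geq 2$ and $0 \leq \mu < n/2$. Auscher, Egert and Kosmala \cite{AEK} recently did the same for $n = 1$ and $0 < \mu < 1/2$. Less is known about (\ref{Quasilinear}). According to \cite[Section 5]{M2} the method of \cite{M1} reaches $n = 2,\, m = 3$. The case $n = m = 2$ is posed as a problem in both papers, and \cite{M2} raises the possibility that solutions are then continuous. We know of no earlier example with $n = 1$.

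Our main theorem says that two equations suffice, in every dimension and for every such rate. We identify $\R^2$ with $\C$, and a complex number with the matrix of multiplication by it.

\begin{thm}\label{main}
Let $n \geq 1$ and $0 \leq \mu < n/2$. There exist $\omega > 0$, a smooth map
$$u : (\R^n \times [-1,0]) \setminus \{(0,0)\} \rightarrow \R^2,$$
and a smooth, uniformly positive definite matrix field $a : \R^2 \rightarrow M^{2 \times 2}$ with $|D^ka(w)| \leq C_k(1+|w|)^{-k}$ for all $k \geq 0$, such that
\begin{equation}\label{Isotropic}
u_t = \sum_{j = 1}^n \partial_j(a(u)\,\partial_j u) \quad \text{in } \R^n \times (-1,0),
\end{equation}
\begin{equation}\label{Rate}
C^{-1}(|x|^2 + |t|)^{-\mu/2} \leq |u(x,t)| \leq C(|x|^2 + |t|)^{-\mu/2},
\end{equation}
and $u(x,0) = |x|^{-\mu - i\omega}$. For the same $u$, one can take $a$ of either of the following types:
\begin{enumerate}
\item[(i)] $a(w)$ is a real symmetric matrix;
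\item[(ii)] $a(w)$ is a complex number, depending only on $|w|$ if $\mu = 0$.
\end{enumerate}
\end{thm}

\begin{rem}
For $\mu = 0$ the solution is bounded and $u(\cdot,0)$ is discontinuous. The case $n = 2,\ \mu = 0$ thus contains Theorem 1.1 of \cite{M1}, and solves the problem above both for symmetric systems and for complex scalar equations. Adding trivial components, we see that in each dimension $n \geq 1$ bounded solutions of (\ref{Quasilinear}) are always continuous if and only if $m = 1$.
\end{rem}

\begin{rem}
The range of $\mu$ is optimal, even for (\ref{Linear}); see Section \ref{Optimality}. In our examples $|Du|$ is comparable to $|x|^{-\mu-1}$ where $|x|/\sqrt{-t}$ is large, so $Du$ is not in $L^p$ near $(0,0)$ for $p = \frac{n+2}{\mu+1}$. This exponent tends to $2$ as $\mu \rightarrow n/2$.
\end{rem}

We next ask how large the singular set can be. Giaquinta and Struwe \cite{GS} proved that a bounded weak solution of (\ref{Quasilinear}) is H\"older continuous off a closed set of parabolic Hausdorff dimension at most $n - \delta$, where $\delta > 0$ depends on the ellipticity constants. (The parabolic distance is $|x-x'| + |t-t'|^{1/2}$.) Adding dummy variables to the case $n = 1$ of Theorem \ref{main} gives dimension $n-1$. Linear systems with measurable coefficients can have very large singular sets when $n \geq 3$ (see \cite{JMS}), and \cite[Section 5]{M2} asks what happens for $n = 2$, where solutions are continuous in space at almost every time. Our second theorem addresses both points. We write $Q_R = (-R,R)^n \times (-R^2,R^2)$.

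\begin{thm}\label{Cantor}
Let $n \geq 1$, $d < n$ and $m = 10n+8$. There exist smooth symmetric coefficients $a$ on $\R^m$ satisfying (\ref{Ellipticity}), a compact set $K \subset Q_1$ of parabolic Hausdorff dimension greater than $d$, and a bounded weak solution $u$ of (\ref{Quasilinear}) in $Q_2$, such that $u$ is smooth on $\overline{Q_2} \setminus K$ and $u(\cdot,t)$ has an essential discontinuity at $x$ for every $(x,t) \in K$. One can arrange either of the following:
\begin{enumerate}
\item[(i)] $K \subset \{t = 0\}$;
\item[(ii)] if $n \leq 2$, the projection of $K$ to the time axis has Hausdorff dimension greater than $d/2$.
\end{enumerate}
\end{thm}

\begin{rem}
Thus $\delta$ in the Giaquinta--Struwe theorem cannot be taken independent of the ellipticity constants. Part (ii) is also optimal: for $n \leq 2$, the times at which a solution of (\ref{Linear}) is discontinuous in space form a set of dimension less than $n/2$ (Proposition \ref{Upper}).
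\end{rem}

\begin{rem}
We have not tried to minimize $m$ in Theorem \ref{Cantor}, and we do not know whether $m = 2$ is possible there. Nor do we determine the smallest ratio $\Lambda/\lambda$ for which singularities occur.
\end{rem}

To prove Theorem \ref{main} we use the spiraling self-similar ansatz of \cite{M2}. The profiles in \cite{M1} and \cite{M2} vanish at the origin. In the plane, the Liouville theorems of those papers force the modulus of such a profile to rise and then fall, and this is what prevents one from writing the coefficients as functions of $u$. Our profile is radial and never vanishes. For $\mu = 0$ its modulus strictly \emph{decreases}, and in general it meets each orbit of the scaling group at most once. We find it by steering a Riccati equation through the complex plane. That device is used in \cite{AEK} for the linear problem with $n = 1$ and no spiraling. Here the path must obey a second pointwise inequality and an integral bound, and the spiraling is what lets us satisfy them.

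The proof of Theorem \ref{Cantor} is independent. We first prescribe a flow of energy from each box of a Cantor construction to the boxes of the next generation, and then realize it by rapidly rotating waves. The first step is in the spirit of Scheffer's examples for the Navier--Stokes inequality \cite{Sch}, and the second recalls the spirals of Nash \cite{Na1}. As in \cite{M1}, extra components make the coefficients functions of the solution.

In Section \ref{Reduction} we reduce Theorem \ref{main} to finding a certain path in $\C$. We construct three arcs of this path in Section \ref{Arcs} and join them in Section \ref{Joining}. Section \ref{Large} contains the proof of Theorem \ref{Cantor}, and Section \ref{Optimality} the matching upper bounds.

\section{Reduction}\label{Reduction}
Let $z = \mu + i\omega$ with $\omega > 0$, and set
\begin{equation}\label{Ansatz}
u(x,t) = (-t)^{-z/2}\,W(r), \quad r = \frac{|x|}{\sqrt{-t}}.
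\end{equation}
For a complex-valued function $A(r)$, the equation $u_t = \dv(A\nabla u)$ becomes
\begin{equation}\label{Profile}
r^{1-n}(r^{n-1}AW')' = \tfrac{1}{2}(zW + rW').
\end{equation}
We use the notation
$$\nu = \frac{rW'}{zW}, \qquad \ell = \frac{2\pi\mu}{|z|^2}.$$

\begin{prop}\label{ProfileReduction}
Let $W$ and $A$ be smooth functions of $r^2 \in [0,\infty)$ that solve (\ref{Profile}), with $W \neq 0$ and $\re A > 0$ everywhere. Suppose that
\begin{enumerate}
\item[(a)] for some $R$ and all $r \geq R$ we have $A = 1$ and $W = r^{-z}E(r^{-2})$, where $E$ is smooth on $[0,\infty)$ and $E(0) = 1$;
\item[(b)] $r^{-2}\im \nu > 0$ on $[0,\infty)$, including in the limit $r = 0$;
\item[(c)] if $\mu > 0$, then $\int_0^{\infty} \im \nu \,\frac{dr}{r} < \ell$.
\end{enumerate}
Then the conclusions of Theorem \ref{main} hold for the map (\ref{Ansatz}).
\end{prop}

\begin{proof}
For $r \geq R$ we have $u = |x|^{-z}E(-t/|x|^2)$. This gives smoothness up to $t = 0$ away from the origin and the formula for $u(\cdot,0)$. Since $|W|$ is comparable to $(1+r)^{-\mu}$, we also have (\ref{Rate}). It remains to construct $a$.

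The function
$$\sigma(w) = \im(z^{-1}\log w)$$
is well defined and smooth from $\C \setminus \{0\}$ to $\R/\ell\mathbb{Z}$. (If $\mu = 0$ the target is $\R$, and $\sigma = -\omega^{-1}\log|w|$.) It does not see the factor $(-t)^{-z/2}$, so
$$\sigma(u(x,t)) = \Sigma(r) := \sigma(W(0)) + \int_0^r \im \nu(s)\,\frac{ds}{s}.$$
By (b), $\Sigma$ has positive derivative with respect to $r^2$ on $[0,\infty)$. By (a) it has a finite limit at infinity, and by (c) the interval $J = [\Sigma(0),\Sigma(\infty)]$ embeds in $\R/\ell\mathbb{Z}$. Hence any smooth function of $r^2$ that is constant for $r \geq R$ is a smooth function of $\Sigma \in J$.

The unit vector $e = z\nu/|z\nu|$ is a smooth function of $r^2$, because $\nu/r^2$ is smooth and does not vanish. In case (ii) let $M_0(r) = A(r)$. In case (i) write $A = A_1 + iA_2$, and let $M_0(r)$ be the linear map with matrix
$$\left(\begin{array}{cc} A_1 & A_2 \\ A_2 & (1+A_2^2)/A_1 \end{array}\right)$$
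in the orthonormal basis $e,\,ie$. In both cases $M_0$ is positive definite, $M_0e = Ae$, and $M_0 = I$ for $r \geq R$. So $M_0(r) = M(\Sigma(r))$ with $M$ smooth on $J$. The positive definite matrices of either type form a convex set, open among the matrices of that type. We can therefore extend $M$ smoothly to $\R/\ell\mathbb{Z}$ with values in this set, and equal to $I$ off a compact set.

Let $O_w$ be multiplication by $w/|w|$, and let $c = \min_{[0,R]}|W| > 0$. Choose a smooth function $0 \leq \chi \leq 1$ that vanishes near $0$ and equals $1$ on $[c,\infty)$, and define
$$a(w) = I + \chi(|w|)\left(O_w\,M(\sigma(w))\,O_w^{-1} - I\right).$$
This field is smooth, uniformly positive definite and of the required type. The derivative bounds hold because the derivatives of order $k \geq 1$ of $\sigma$ and of $O_w$ are homogeneous of degree $-k$.

For $-1 \leq t < 0$ we have $|u| \geq |W(r)|$. So at points where $|u| < c$ we have $r > R$ and $M_0 = I$, and therefore $a(u) = O_uM_0(r)O_u^{-1}$ everywhere. Finally $\partial_ju = uz\nu\,x_j/|x|^2$ is a real multiple of $O_ue$. Thus $a(u)\partial_ju = A\,\partial_ju$, and (\ref{Isotropic}) follows from (\ref{Profile}).
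\end{proof}

We now lower the order of (\ref{Profile}). Define $\zeta$ by
\begin{equation}\label{Flux}
AW' = \tfrac{1}{2}zr\zeta W, \quad \text{that is,} \quad A = \frac{r^2\zeta}{2\nu},
\end{equation}
and let a dot denote the derivative in $\tau = \log r$. The left side of (\ref{Profile}) is $\frac{1}{2}z(\dot\zeta + n\zeta + z\zeta\nu)W$, and the right side is $\frac{1}{2}z(1+\nu)W$. So where $z\zeta \neq 1$, equation (\ref{Profile}) is equivalent to
\begin{equation}\label{Riccati}
\nu = \frac{\dot\zeta + n\zeta - 1}{1 - z\zeta}.
\end{equation}

We will choose $\zeta$ and take (\ref{Riccati}) as the definition of $\nu$. Call a path $\zeta(\tau)$ \emph{admissible} if $z\zeta \neq 1$ and $\nu$ lies in the open convex cone
$$\mathcal{C}(\zeta) = \{v \in \C : \im v > 0, \ \re(v\bar\zeta) > 0\}.$$
The first inequality corresponds to (b), and the second to $\re A > 0$. The \emph{cost} of the path is $\int \im \nu\,d\tau$. Both notions are invariant under translation in $\tau$.

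\section{Building Blocks}\label{Arcs}
Since $\mu < n/2$, we can fix $\delta$ with $\frac{\mu}{n-\mu} < \delta < 1$. Put
$$q = \epsilon + i, \qquad k(\theta) = \frac{z}{n-z}\,e^{q\theta},$$
and fix $\omega,\,\epsilon > 0$ so small that
\begin{equation}\label{Parameters}
|k| \leq \delta \text{ on } [0,2\pi], \qquad \epsilon \leq \frac{1-\delta}{4}, \qquad \omega\log\frac{1+\delta}{1-\delta} < \pi\mu \ \text{ if } \mu > 0.
\end{equation}

\subsection{The Inner Arc}
This arc runs from $1/n$ through the first quadrant to the imaginary axis.

\begin{lem}\label{Inner}
There is an admissible path $\zeta$ on an interval $0 < r \leq r_1$ that ends at a point $iy_0$ with $y_0 > 0$, and has cost less than $\ell$ if $\mu > 0$. It is a smooth function of $r^2 \in [0,r_1^2]$, with $\zeta(0) = 1/n$ and $\lim_{r \rightarrow 0}\nu/r^2 \in \mathcal{C}(1/n)$.
\end{lem}

\begin{proof}
Let $\gamma(\theta) = \frac{k}{z(1+k)}$. Then $\gamma(0) = 1/n$, and
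\begin{equation}\label{GammaIdentities}
1 - z\gamma = \frac{1}{1+k}, \qquad \frac{\gamma'}{1-z\gamma} = q\gamma = \frac{(\log(1+k))'}{z}, \qquad \frac{n\gamma - 1}{1-z\gamma} = e^{q\theta}-1.
\end{equation}
Since $\re\frac{1}{1+k} > \frac12$ for $|k| < 1$, on $[0,2\pi]$ we have
$$(\arg\gamma)' = \im\frac{q}{1+k} \geq \frac{1}{2} - \frac{\epsilon}{1-\delta} \geq \frac14.$$
So $\arg\gamma$ increases from $0$ to $\pi/2$ on some interval $[0,\theta_1] \subset [0,2\pi]$. There $\im(q\gamma) = \re\gamma + \epsilon\im\gamma > 0$ and $\re(q\gamma\bar\gamma) = \epsilon|\gamma|^2 > 0$, that is, $q\gamma \in \mathcal{C}(\gamma)$.

We traverse $\gamma$ quickly. For $B$ large take $\zeta = \gamma(\theta)$, where
$$\theta = \frac{r^2}{1 - Br^2/2}, \quad \text{so that} \quad \dot\theta = \theta(2+B\theta),$$
and stop when $\theta = \theta_1$. By (\ref{Riccati}) and (\ref{GammaIdentities}),
\begin{equation}\label{InnerNu}
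\frac{\nu}{\dot\theta} = q\gamma + \frac{1}{2+B\theta}\cdot\frac{e^{q\theta}-1}{\theta}.
\end{equation}
At $\theta = 0$ the quotient $(e^{q\theta}-1)/\theta$ equals $q \in \mathcal{C}(1/n)$. Hence it lies in $\mathcal{C}(\gamma(\theta))$ on an interval $[0,\theta_0]$ independent of $B$, and by convexity so does the right side of (\ref{InnerNu}). On $[\theta_0,\theta_1]$ the last term in (\ref{InnerNu}) is $O(1/B)$, so the same holds for $B$ large. This proves admissibility. It also gives the statement at $r = 0$, since $\dot\theta/r^2 \rightarrow 2$.

By (\ref{InnerNu}) and (\ref{GammaIdentities}), as $B \rightarrow \infty$ the cost tends to
$$\im\frac{L}{z} = \frac{\mu\im L - \omega\re L}{|z|^2}, \qquad L = \log(1+k(\theta_1)) - \log(1+k(0)).$$
Because $|k| \leq \delta$, we have $|\im L| < \pi$ and $|\re L| \leq \log\frac{1+\delta}{1-\delta}$. If $\mu > 0$ the limit is thus less than $\ell$, by (\ref{Parameters}).
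\end{proof}

\subsection{The Outer Arc}
For large $r$ we use a solution of the heat equation. Let $W_{\infty} = r^{-z}E(r^{-2})$, where
$$E(p) = 1 + \frac{1}{\Gamma(z/2)}\int_0^{\infty} e^{-s}s^{\frac{z}{2}-1}\left[(1+4ps)^{\frac{n-z}{2}-1} - 1\right]ds.$$
When $A = 1$, (\ref{Profile}) is Kummer's equation with parameters $\frac z2,\,\frac n2$ in the variable $r^2/4$. For $\re z > 0$ the formula above is the standard integral representation of its solution $2^{-z}U(\frac z2,\frac n2,\frac{r^2}{4})$; see \cite[13.4.4]{NIST}. The formula is analytic in $z$ for $\re z > -2$, so $W_{\infty}$ is a solution for $\mu = 0$ as well. Differentiating under the integral, we see that $E$ is smooth on $[0,\infty)$, with $E(0) = 1$ and $E'(0) = z(n-2-z)$.

The functions $\nu$ and $\zeta$ associated with $W_{\infty}$ and $A = 1$ are therefore
$$\nu_{\infty} = -1 - 2(n-2-z)r^{-2} + O(r^{-4}), \qquad \zeta_{\infty} = 2r^{-2}\nu_{\infty}.$$
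In particular $\im\nu_{\infty} = 2\omega r^{-2} + O(r^{-4})$ and $\re(\nu_{\infty}\bar\zeta_{\infty}) = 2r^{-2}|\nu_{\infty}|^2$. Since $\omega > 0$, we obtain:

\begin{lem}\label{Outer}
For $R$ large the path $\zeta_{\infty}$ is admissible on $\{r \geq R\}$, with cost $O(R^{-2})$. It lies in the open second quadrant and tends to $0$.
\end{lem}

\subsection{The Middle Arc}
The gap between these two arcs can be crossed at almost no cost.

\begin{lem}\label{Middle}
For $R$ large there are smooth admissible paths from $iy_0$ to $\zeta_{\infty}(R)$, defined on compact intervals, with arbitrarily small cost.
\end{lem}

\begin{proof}
We follow the straight segment. Its direction is $-(\kappa+i)$ with $\kappa > 0$, and its points are $\zeta = -x+iy$ with $0 \leq x \leq |\zeta_{\infty}(R)|$ and $0 < y \leq y_0$. As $R \rightarrow \infty$, both $\kappa$ and $\max x$ tend to $0$. On the segment,
$$1 - z\zeta = (1+\mu x+\omega y) - i(\mu y - \omega x) \neq 0.$$

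We first find the speed $c$ at which $\nu$ is a real number $-\beta$. By (\ref{Riccati}) this means $c(\kappa+i) = n\zeta - 1 + \beta(1-z\zeta)$. The solution is
$$\beta = \frac{1+nx+\kappa ny}{P}, \qquad c = (n-\beta\mu)y + \beta\omega x,$$
where $P = 1+\mu x+\omega y + \kappa(\mu y-\omega x)$. For $R$ large we have $P > 0$ and $0 < \beta < 2$ on the whole segment. Since $2\mu < n$, it follows that $c > 0$.

Now fix $R$ and move slightly more slowly, with $\dot\zeta = -(1-\eta)c(\kappa+i)$ and $0 < \eta < 1/2$. The travel time is bounded independently of $\eta$, and
$$\nu = -\beta + \eta c\,\frac{\kappa+i}{1-z\zeta}, \qquad \im\nu = \frac{\eta cP}{|1-z\zeta|^2} > 0.$$
For $\eta$ small we also have $\re\nu < 0$, so $\re(\nu\bar\zeta) = -x\re\nu + y\im\nu > 0$. The path is admissible and its cost is $O(\eta)$.
\end{proof}

\section{Joining the Arcs}\label{Joining}
Fix the inner arc, then take $R$ large, and then choose a middle arc of small cost. Translate the first two arcs in $\tau$ so that, together with $\zeta_{\infty}|_{\{r \geq R\}}$, they form a continuous path on $\R$. If $\mu > 0$ we make these choices so that the total cost is less than $\ell$.

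This path is smooth except for two corners, which we round off. Let $\tau_0$ be a corner, with one-sided velocities $v_{\pm}$. Since $\nu$ is affine in $\dot\zeta$, the admissible velocities at $\zeta(\tau_0)$ form a convex set, which contains the segment $[v_-,v_+]$. Admissibility is an open condition, so it holds whenever the position is close to $\zeta(\tau_0)$ and the velocity is close to this segment. Let $0 \leq \psi \leq 1$ be a smooth cutoff supported in $(-1,1)$ and equal to $1$ near $0$, let $\zeta_h$ be the mollification of $\zeta$ at scale $h^2$, and replace $\zeta$ by
$$\zeta + \psi\left(\frac{\tau-\tau_0}{h}\right)(\zeta_h - \zeta).$$
The new path is smooth near $\tau_0$, with velocity $(1-\psi)\dot\zeta + \psi\dot\zeta_h + O(h)$. On $\{|\tau-\tau_0| \leq h\}$ this is within $O(h)$ of $[v_-,v_+]$. So for $h$ small the path stays admissible, and the cost changes by $O(h)$.

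\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $\zeta$ be the smoothed path and define $\nu$ by (\ref{Riccati}). Then $\zeta$ and $\nu/r^2$ are smooth functions of $r^2 \in [0,\infty)$, and $\nu/r^2 \in \mathcal{C}(\zeta)$ everywhere. Set
$$W = c_0\exp\left(z\int_0^r \nu(s)\,\frac{ds}{s}\right), \qquad A = \frac{r^2\zeta}{2\nu}.$$
These are smooth functions of $r^2$ that solve (\ref{Profile}), and $\re A > 0$. For large $r$ we have $\zeta = \zeta_{\infty}$ and $\nu = \nu_{\infty}$. There $A = 1$, and $W = W_{\infty}$ for a suitable $c_0 \neq 0$. This is hypothesis (a) of Proposition \ref{ProfileReduction}. Hypothesis (b) holds because $\nu/r^2 \in \mathcal{C}(\zeta)$, and (c) is the bound on the cost.
\end{proof}

\begin{rem}
For $\mu = 0$ we have $r(\log|W|)' = -\omega\im\nu < 0$. The Liouville theorems of \cite{M1} and \cite{M2} for bounded planar profiles assume the opposite monotonicity.
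\end{rem}

\section{An Example with a Large Singular Set}\label{Large}
In this section we prove Theorem \ref{Cantor}; the notation is independent of the preceding sections. We construct a map $u$ and a flux $F$ with $u_t = \dv F$ and $F : Du > 0$, and then show that $F = a(u)Du$.

\subsection{Definition of $K$}
For an integer $L \geq 2$ let $N = L^n$ and $\rho = \frac{1}{8L}$, so that
\begin{equation}\label{Subcritical}
N\rho^n < 1.
\end{equation}
Let $x_1,\dots,x_N$ be the points of the grid $\{-\frac12 + \frac jL : 0 \leq j < L\}^n$, which has spacing $8\rho$. In case (i) let $t_i = 0$, and in case (ii) let $t_i = -\frac12 + \frac{i-1}{N}$. Define
$$S_i(y,s) = (x_i + \rho y,\, t_i + \rho^2s).$$
The boxes $S_i(\overline{Q_3})$ lie in $Q_1$ and have disjoint spatial projections. For a word $I = i_1 \cdots i_k$ of length $|I| = k \geq 0$ write $S_I = S_{i_1} \circ \cdots \circ S_{i_k}$. We call $I$ the parent of the words $Ii$, and we call $I$ even or odd according to its length. Let
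$$K = \bigcap_{k \geq 0}\ \bigcup_{|I| = k} S_I(\overline{Q_3}).$$

The spatial projection of $K$ is a self-similar set made of $N$ disjoint copies of itself at scale $\rho$. It therefore has Hausdorff dimension (see \cite{H})
$$d_L = \frac{\log N}{\log(1/\rho)} = \frac{n\log L}{\log(8L)},$$
and the parabolic dimension of $K$ is at least $d_L$. In case (ii) we have $1/N \geq 64\rho^2$, so the time projection is made of $N$ disjoint copies at scale $\rho^2$ and has dimension $d_L/2$. We fix $L$ with $d_L > d$.

Let
$$\Omega = Q_3 \setminus \bigcup_i S_i(\overline{Q_1}), \qquad \mathcal{D} = \overline{Q_2} \setminus \bigcup_i S_i(Q_2).$$
Then $\mathcal{D}$ is a compact subset of the open set $\Omega$, and the sets $S_I(\mathcal{D})$ cover $\overline{Q_2} \setminus K$. The family $S_I(\Omega)$ is locally finite off $K$, and two distinct members can meet only if one word is the parent of the other. In particular, a point lies in $S_I(\Omega)$ for at most one even word and at most one odd word.

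\subsection{The Flow of Energy}
In the next lemma $e$ plays the role of an energy density and $j$ that of a current. A box receives the energy $b$, dissipates $g$, and passes the rest to the next generation.

\begin{lem}\label{Energy}
There are nonnegative $e,\,g,\,b \in C^{\infty}_c(\Omega)$ and a field $j \in C_c^{\infty}(\Omega;\R^n)$ such that $g = 1$ on $\mathcal{D}$, $b = 0$ on $\overline{Q_2}$, and
\begin{equation}\label{Balance}
-e_s + \dv j = g - b + \rho^{-2}\sum_i b \circ S_i^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Choose $g \geq 0$ equal to $1$ on $\mathcal{D}$ and compactly supported in
$$\Omega' = (Q_3 \cap \{s > -5\}) \setminus \bigcup_i S_i(\overline{Q_{3/2}}).$$
Let $\kappa(s)$ be smooth and nondecreasing, with $\kappa = 0$ for $s \leq -8$ and $\kappa = 1$ for $s \geq -6$. By (\ref{Subcritical}) there is a nonnegative $\beta \in C_c^{\infty}((-3,3)^n)$ with $\int\beta = (1-N\rho^n)^{-1}\iint g$. Put
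$$b = \kappa'(s)\beta(y), \qquad h = g + \rho^{-2}\sum_i b \circ S_i^{-1}.$$
Then $h \geq 0$ is supported in $\Omega'$, and $\iint h = \iint g + N\rho^n\int\beta = \int\beta$.

We first move aside the part of $h$ that lies above the holes of $\Omega$. Take $\psi \in C_c^{\infty}((-\frac32,\frac32)^n)$ with $0 \leq \psi \leq 1$ and $\psi = 1$ on $[-\frac54,\frac54]^n$. Let $h_i = h\,\psi((y-x_i)/\rho)$ for $s > t_i$, and $h_i = 0$ otherwise. This function is smooth, since $h = 0$ on $S_i(Q_{3/2})$. With $\mathbf{e}_1,\dots,\mathbf{e}_n$ the standard basis, define
$$\tilde h = h + \sum_i \big(h_i(y-3\rho\mathbf{e}_1,s) - h_i(y,s)\big), \qquad j_0 = \mathbf{e}_1\sum_i\int_0^{3\rho} h_i(y-v\mathbf{e}_1,s)\,dv.$$
Then $\tilde h \geq 0$ and $h = \tilde h + \dv j_0$. Because the grid has spacing $8\rho$, both $\tilde h$ and $j_0$ are compactly supported in $\Omega \cap \{s > -5\}$, and $\tilde h$ vanishes on each column $S_i((-\frac54,\frac54)^n \times (-2,\infty))$. Hence
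$$e(y,s) = \kappa(s)\int_s^{\infty}\tilde h(y,s')\,ds'$$
is nonnegative and compactly supported in $\Omega$. It satisfies $-e_s = \tilde h - \kappa'H$, where $H(y) = \int_{\R}\tilde h\,ds$. The function $H - \beta$ has integral zero, so it equals $\dv j_1$ for some $j_1 \in C_c^{\infty}((-3,3)^n;\R^n)$. With $j = j_0 + \kappa'j_1$ we get $-e_s + \dv j = h - b$, which is (\ref{Balance}).
\end{proof}

\subsection{Definition of $u$}
Given a smooth vector-valued function $V(y,s)$ and an index $l$, the pair
\begin{equation}\label{Pair}
U = \partial_lV, \qquad G = V_s \otimes \mathbf{e}_l
\end{equation}
satisfies $U_s = \dv G$ and $G : DU = V_s \cdot \partial_l^2V$. If we stack several such pairs, the quantities $G : DU$ add. We use pairs of two kinds. Fix $\chi \in C_c^{\infty}(\Omega)$ equal to $1$ near $\mathcal{D}$ and near the supports of $e$ and $j$.

\vspace{2mm}

{\bf Waves.} For $\delta > 0$ choose $c$ so large that the radicands below are positive. For $l = 1,\dots,n$ and both signs let
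$$V_{l,\pm} = \xi^{-1}\varphi_{l,\pm}\exp\big(i\xi(y_l \pm cs)\big), \qquad \varphi_{l,\pm} = \chi\left(\frac{e+\delta}{n} \pm \frac{j \cdot \mathbf{e}_l}{2c}\right)^{1/2}.$$
Dropping the subscripts, we compute
$$\re\big(V_s\,\overline{\partial_l^2V}\big) = -\tfrac12(\varphi^2)_s \pm c\,\partial_l(\varphi^2) + \xi^{-2}\varphi_s\,\partial_l^2\varphi.$$
The sum over $l$ and both signs is $-e_s + \dv j - \delta(\chi^2)_s + O(\xi^{-2})$. The waves use $4n$ real components.

\vspace{2mm}

{\bf A label.} This pair depends on a parameter $\theta \in \R$. In (\ref{Pair}) take $l = 1$ and $V = \epsilon Z$, where
$$Z = \chi \cdot \left(1,\ y_1,\ \tfrac12y_1^2,\ y_1y_2,\ \dots,\ y_1y_n,\ y_1s,\ y_1\theta\right) \in \R^{n+4}.$$
The first component of $T := \partial_1Z$ is $\partial_1\chi$, and where it vanishes we have $T = \chi \cdot (0,1,y,s,\theta)$. Consequently, writing $q = (y,s,\theta)$,
\begin{equation}\label{Label}
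T(q) = (0,1,q) \text{ near } \mathcal{D} \times \R, \qquad T^{-1}(T(q)) = \{q\} \text{ for } q \in \mathcal{D} \times \R.
\end{equation}

\vspace{2mm}

Stack the waves and the label to obtain $U(y,s,\theta) \in \R^{5n+4}$ and $G(y,s,\theta)$. Taking $\delta$ small, then $\xi$ large and $\epsilon$ small, we have
\begin{equation}\label{Block}
U_s = \dv G, \qquad |G : DU + e_s - \dv j| \leq \tfrac14\rho^2\,\mathbf{1}_{\Omega} \quad \text{for } \theta \in [0,1].
\end{equation}

The parameter $\theta$ records the ancestry of a box. Let $f_i(\theta) = \frac{\theta+2i}{2N+1}$, and put $\theta_{\emptyset} = 0$ and $\theta_{Ii} = f_i(\theta_I)$. The sets
\begin{equation}\label{Intervals}
\{0\},\ f_1([0,1]),\ \dots,\ f_N([0,1])
\end{equation}
are disjoint compact subsets of $[0,1]$. For $X = (x,t)$ let
$$u_I(X) = U(S_I^{-1}X,\theta_I), \qquad F_I(X) = \rho^{-|I|}G(S_I^{-1}X,\theta_I),$$
and define
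$$u = \Big(\sum_{I \text{ even}}u_I,\ \sum_{I \text{ odd}}u_I\Big) \in \R^{10n+8}, \qquad F = \Big(\sum_{I \text{ even}}F_I,\ \sum_{I \text{ odd}}F_I\Big).$$

The terms in each sum have disjoint supports, so $u$ is bounded. It is smooth off $K$. The words of length $k$ contribute at most $C(N\rho^n)^k$ to $\iint(|u|^2 + |Du|^2 + |F|^2)$. By (\ref{Subcritical}) the series for $u,\,Du$ and $F$ converge in $L^2$, and $u_t = \dv F$ in the sense of distributions on $\R^{n+1}$.

Now rescale (\ref{Block}) and (\ref{Balance}) and sum over all words. The terms involving $b$ telescope to $-b$, which vanishes on $\overline{Q_2}$. At a point of $S_I(\mathcal{D})$ the terms involving $g$ contribute at least $\rho^{-2|I|}$. The errors there come from $I$ and from at most one other word, of length at most $|I|+1$. Therefore
\begin{equation}\label{Positive}
\rho^{2|I|}\,F : Du \geq 1 - \tfrac14\rho^2 - \tfrac14 \geq \tfrac12 \quad \text{on } S_I(\mathcal{D}).
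\end{equation}

\subsection{Construction of the Coefficients}
Let $\Gamma \subset \R^m$ be the closure of $u(Q_2 \setminus K)$, a compact set.

\begin{lem}\label{Local}
Each $p \in \Gamma$ has a neighborhood $O$ carrying smooth, symmetric, positive definite coefficients $a_O$, such that $F = a_O(u)Du$ at all points of $Q_2 \setminus K$ where $u \in O$.
\end{lem}

\begin{proof}
Choose points $X_k \in S_{I_k}(\mathcal{D})$ of $Q_2 \setminus K$ with $u(X_k) \rightarrow p$. After passing to a subsequence, the words $I_k$ have the same parity, say even, and $(S_{I_k}^{-1}X_k,\theta_{I_k}) \rightarrow q \in \mathcal{D} \times [0,1]$. The label components in the even half of $p$ are then $\epsilon T(q) \neq 0$. Let $\pi : \R^m \rightarrow \R^{n+2}$ be the linear map that takes the last $n+2$ of these components and divides them by $\epsilon$, so that $\pi(p) = q$.

Suppose that $u(X) \in O$, where $O$ is a small neighborhood of $p$. The even label of $u(X)$ is nonzero, so $X \in S_I(\Omega)$ for a unique even word $I$, and this label is $\epsilon T(q')$ with $q' = (S_I^{-1}X,\theta_I)$. By (\ref{Label}) and compactness, $q'$ is as close to $q$ as we wish if $O$ is small enough. This has two consequences. First, $q' = \pi(u(X))$. Second, $\theta_I$ lies in the same one of the sets (\ref{Intervals}) for all such $X$. So either $I$ is always empty, or $I$ always ends with the same letter $i$.

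Only $I$, its parent and its children contribute to $u$ and $F$ on $S_I(\Omega)$. Hence for $Y \in \Omega$ we have $u(S_IY) = \mathcal{U}(Y,\theta_I)$ and $\rho^{|I|}F(S_IY) = \mathcal{G}(Y,\theta_I)$, where
\begin{align*}
\mathcal{U}(Y,\theta) &= \Big(U(Y,\theta),\ \ U(S_iY,f_i^{-1}\theta) + \sum_{l=1}^N U(S_l^{-1}Y,f_l\theta)\Big), \\
\mathcal{G}(Y,\theta) &= \Big(G(Y,\theta),\ \ \rho\,G(S_iY,f_i^{-1}\theta) + \rho^{-1}\sum_{l=1}^N G(S_l^{-1}Y,f_l\theta)\Big).
\end{align*}
(If $I$ is empty, omit the terms containing $i$.) These are smooth functions of $(Y,\theta)$ that do not otherwise depend on $I$. Setting $P = (D_y\mathcal{U}) \circ \pi$ and $\Phi = \mathcal{G} \circ \pi$, we obtain
$$\rho^{|I|}Du(X) = P(u(X)), \qquad \rho^{|I|}F(X) = \Phi(u(X)).$$
Applying (\ref{Positive}) at $X_k$ and letting $k \rightarrow \infty$ gives $\Phi : P \geq \frac12$ at $p$. Shrink $O$ so that $\Phi : P > 0$ on $O$, and define
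$$a_O = \mathrm{Id} - \frac{P \otimes P}{|P|^2} + \frac{\Phi \otimes \Phi}{\Phi : P}.$$
This field is smooth and symmetric, and $a_OP = \Phi$. Its quadratic form is a sum of two nonnegative terms. The first vanishes only on multiples of $P$, and the second is positive at $P$. So $a_O$ is positive definite.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Cantor}}]
Cover $\Gamma$ by finitely many bounded neighborhoods from Lemma \ref{Local}, and use the identity coefficients on $\R^m \setminus \Gamma$. A subordinate partition of unity combines these into smooth, symmetric, positive definite coefficients $a$ on $\R^m$. They equal the identity off a compact set, so (\ref{Ellipticity}) holds. We have $F = a(u)Du$ on $Q_2 \setminus K$, and $K$ has measure zero. Thus $u$ is a weak solution of (\ref{Quasilinear}) in $Q_2$.

Let $(x,t) \in K$. There are arbitrarily long words $I$ with $(x,t) \in S_I(Q_1)$. Consider the second label component in the half of $u$ with the parity of $I$. It equals $\epsilon$ near the lateral boundary of $S_I(Q_2)$, and $0$ near the lateral boundary of $S_I(Q_3)$. Both boundaries meet the slice at time $t$. So the essential oscillation of $u(\cdot,t)$ is at least $\epsilon$ on every ball centered at $x$.
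\end{proof}

\section{Optimality}\label{Optimality}
We finish by checking that the range of $\mu$ in Theorem \ref{main} and the dimension in Theorem \ref{Cantor}(ii) cannot be improved. Both facts are routine consequences of known estimates; for the first, compare \cite[Theorem 2.3]{M2}. We take weak solutions to be continuous in time with values in $L^2_{loc}$.

\begin{prop}\label{Upper}
Let $u$ be a weak solution of (\ref{Linear}), with coefficients satisfying (\ref{Ellipticity}).
\begin{enumerate}
\item[(i)] If $u$ satisfies (\ref{Rate}) in $\R^n \times (-1,0)$, then $\mu < n/2$.
\item[(ii)] If $n \leq 2$, then $u(\cdot,t)$ is continuous for all $t$ outside a set of Hausdorff dimension less than $n/2$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\psi(x)$ be a cutoff equal to $1$ on $B_1$. The energy inequality gives
$$\frac{d}{dt}\int|u|^2\psi^2\,dx \leq C\int|u|^2|\nabla\psi|^2\,dx,$$
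and the right side is bounded by (\ref{Rate}). By Fatou's lemma, $|x|^{-2\mu}$ is integrable on $B_1$.

(ii) By \cite{GS}, $Du \in L^p_{loc}$ for some $p \in (2,3)$ depending only on $n,\,m,\,\lambda,\,\Lambda$. Fix $\gamma$ with $\frac{n+2-p}{2} < \gamma < \frac n2$. Let $B \times J$ be a cylinder compactly contained in the domain, and let $f(t) = \int_B|Du|^p\,dx$. Since $f \in L^1(J)$, the Vitali covering lemma shows that
$$\int_{t-r^2}^{t+r^2}f = O(r^{2\gamma}) \quad \text{as } r \rightarrow 0$$
for all $t \in J$ outside a set of $\gamma$-dimensional Hausdorff measure zero. For such $t$ and small balls $B_{2r}(x) \subset B$, the Caccioppoli and Poincar\'e inequalities for solutions (see \cite{GS}), followed by H\"older's inequality, give
$$\inf_{c \in \R^m}\int_{B_r(x)}|u(\cdot,t)-c|^2 \leq C\int_{t-4r^2}^t\int_{B_{2r}(x)}|Du|^2 \leq C_t\,r^{n+2\alpha},$$
where $\alpha = 1 - \frac{n+2-2\gamma}{p} > 0$. By Campanato's criterion $u(\cdot,t)$ is continuous in $B$. Countably many such cylinders cover the domain, so the exceptional times have dimension at most $\gamma$.
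\end{proof}

\end{document}
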